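\documentclass{amsart}
\usepackage{amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\MIN}{\mathcal{MIN}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}

\begin{document}
\title[Von Neumann equivalence rigidity]{Von Neumann equivalence rigidity\\ of the mapping class group}
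\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a discrete group which is von Neumann equivalent to the mapping class group of a compact orientable surface with higher complexity, or to a finite direct product of such groups, is commensurable with it up to finite kernel. This extends Kida's rigidity theorem from measure spaces to non-commutative couplings. We also classify one-sided couplings which do not increase complexity, determine all ${\rm II}_1$ factors von Neumann equivalent to the associated group factors, and obtain W$^*$-superrigidity for every finite index subgroup of the automorphism group of the curve complex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-int}

Our aim is to show that the measure equivalence rigidity of the mapping class group persists when measure spaces are replaced by von Neumann algebras. All discrete groups below are countable. A \emph{fundamental domain} for an action on a von Neumann algebra is a projection whose translates add up to $1$. The following equivalence relation is due to Ishan-Peterson-Ruth \cite{ipr}.

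\begin{defn}
A \emph{coupling from $\Gamma$ to $\Lambda$} is a non-zero von Neumann algebra $\cA$ with a faithful normal semifinite trace $\Tr$ and a trace-preserving action of $\Gamma\times\Lambda$, such that each of $\Gamma$ and $\Lambda$ has a fundamental domain and that of $\Lambda$ has finite trace. The groups are \emph{von Neumann equivalent} if there is a coupling in which both fundamental domains have finite trace.
\end{defn}

For abelian $\cA$ this is Gromov's measure equivalence. An isomorphism $L(\Gamma)\simeq L(\Lambda)$ of group von Neumann algebras also gives a von Neumann equivalence, with $\cA=\bB(\ell^2\Gamma)$. Amenability, property (T) and proper proximality are invariants of this relation \cite{ipr}, and Drimbe-Vaes \cite{dv} found uncountably many equivalence classes. We know of no earlier example of an infinite group whose class consists only of the groups commensurable with it up to finite kernel.

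For a connected compact orientable surface $M=M_{g,p}$ of genus $g$ with $p$ boundary components, let $\Gamma(M)$ be the mapping class group and put $\kappa(M)=3g+p-4$. In order to treat direct products at the same time, we allow disconnected surfaces. Then $\Gamma(M)$ means the product of the groups of the components, and the curve complex $C=C(M)$ is the join of their curve complexes. We say that $M\neq\emptyset$ has \emph{higher complexity} if $\kappa>0$ for every component. Let $\xi(M)$ be the number of curves in a pants decomposition of $M$.

Kida \cite{kida-me} proved that a group measure equivalent to such a $\Gamma(M)$ is commensurable with it up to finite kernel. His work has recently been extended in two directions. Gurieva \cite{gur} showed, for connected $M$, that a measurable embedding of $\Gamma(M)$ into itself is a measure equivalence, that Kida's conclusion holds for groups measurably bi-embeddable with $\Gamma(M)$, and that measurable embeddings do not decrease complexity. Chifan-Flood-Suzuki \cite{cfs}, using Chifan's relative solidity theorem \cite{chifan}, proved that $L(\Gamma)$ determines $\Gamma$ when $\Gamma=\Gamma(M_{g,0})$ with $g\geq3$, or when $\Gamma$ is the central quotient of the braid group or the pure braid group on at least five strands. Our main result is the following.

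\begin{thm}\label{thm-main}
Let $M$ have higher complexity. For a discrete group $\Lambda$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Lambda$ is von Neumann equivalent to $\Gamma(M)$;
\item[(ii)] there are couplings from $\Gamma(M)$ to $\Lambda$ and from $\Lambda$ to $\Gamma(M)$;
\item[(iii)] there is a homomorphism $\Lambda\to\Aut(C(M))$ with finite kernel and with image of finite index.
\end{enumerate}
\end{thm}

\begin{rem}
The range of surfaces is optimal. If $M$ is connected, $\kappa(M)\leq0$ and $\Gamma(M)$ is infinite, then $\Gamma(M)$ is virtually a non-abelian free group. It is then measure equivalent to the fundamental groups of closed hyperbolic surfaces.
\end{rem}

Theorem \ref{thm-main} comes from a description of couplings between mapping class groups.

\begin{thm}\label{thm-taut}
Let $M_1$, $M_2$ have higher complexity and satisfy $\xi(M_2)\leq\xi(M_1)$. Let $\Gamma_i$ be a finite index subgroup of $\Aut(C(M_i))$, let $\cA$ be a coupling from $\Gamma_1$ to $\Gamma_2$, and let $I$ be the set of isomorphisms $C(M_1)\to C(M_2)$. Then there is a unique family $(E_\varphi)_{\varphi\in I}$ of projections in $\cA$ such that
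\begin{equation}\label{eq-equiv}
\sum_{\varphi\in I}E_\varphi=1,\qquad(\gamma_1,\gamma_2)(E_\varphi)=E_{\gamma_2\varphi\gamma_1^{-1}}\quad(\gamma_i\in\Gamma_i).
\end{equation}
In particular $I\neq\emptyset$. Moreover, fundamental domains for $\Gamma_1$ have finite trace.
\end{thm}

We say nothing about couplings with $\xi(M_2)>\xi(M_1)$. Finite index subgroups of $\Aut(C)$ have infinite conjugacy classes, so their von Neumann algebras are ${\rm II}_1$ factors. For connected $M\neq M_{1,2},M_{2,0}$ they include all finite index subgroups of $\Gamma(M)$. The next theorem thus extends the results of \cite{cfs} to all these groups, to their products, and to amplifications and embeddings. We write $u_\gamma$ for the canonical unitaries.

\begin{thm}\label{thm-wstar}
\begin{enumerate}
\item[(i)] Let $\Gamma_1$, $\Gamma_2$, $I$ be as in Theorem \ref{thm-taut} and let $\theta\colon L(\Gamma_1)\to L(\Gamma_2)^t$, $t>0$, be a unital normal embedding. Then $t$ is an integer and the image of $\theta$ has finite index. If $t=1$, then $\theta(u_\gamma)=\chi(\gamma)wu_{\varphi\gamma\varphi^{-1}}w^*$ for a character $\chi$, a unitary $w$ and some $\varphi\in I$ with $\varphi\Gamma_1\varphi^{-1}\subset\Gamma_2$.
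\item[(ii)] Let $M$ have higher complexity and let $\Gamma$ have finite index in $\Aut(C(M))$. If $\Lambda$ is any discrete group with $L(\Lambda)\simeq L(\Gamma)^t$, then $t=1$ and $\Lambda\simeq\Gamma$.
\end{enumerate}
\end{thm}

Von Neumann equivalence is defined in \cite{ipr} for ${\rm II}_1$ factors as well (see Section \ref{sec-factor}). One may therefore drop the assumption that the unknown object is a group.

\begin{thm}\label{thm-factor}
Let $\Gamma$ be as in Theorem \ref{thm-wstar} {\rm (ii)}. A ${\rm II}_1$ factor is von Neumann equivalent to $L(\Gamma)$ if and only if it is an amplification of a twisted group factor $L_\omega(\Lambda)$, where $\Lambda$ has finite index in $\Aut(C(M))$ and $\omega\in Z^2(\Lambda,\mathbb{T})$.
\end{thm}

The plan for Theorem \ref{thm-taut} is that of Ivanov and Kida: recognize Dehn twists, and then obtain a map of curve complexes. Since no groupoid is available, we work in $\cA$ itself. In Section \ref{sec-fix} we attach to each abelian subgroup of $\Gamma_1$ a projection-valued random subsurface of $M_2$, and we control its centralizer. The relative solidity theorem of \cite{chifan} assumes an amenable coefficient algebra and local reflexivity, which a general coupling does not provide. We use a norm estimate for free groups instead. In Section \ref{sec-dehn}, counting complexity along a pants decomposition produces projections $P(\alpha,c)$, to be read as ``$\alpha$ is sent to $c$''. In Section \ref{sec-part} we prove that they all commute. A matrix of projections indexed by pairs of curves, and the use of Farey graphs to obtain commutation relations, appear in \cite{cfs} for an isomorphism of group factors. Our proofs do not rely on the results of \cite{chifan}, \cite{cfs} or \cite{gur}. Section \ref{sec-rig} contains a non-commutative form of Furman's argument \cite{furman} and the proof of Theorem \ref{thm-main}. Theorems \ref{thm-wstar} and \ref{thm-factor} are proved in Section \ref{sec-factor}.

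\section{Preliminaries}

\subsection{The mapping class group}\label{subsec-mcg}

Let $M$ have higher complexity. A \emph{curve} is a vertex of $C(M)$, and a \emph{multicurve} is a simplex or the empty set. Two curves \emph{cross} if their geometric intersection number $i$ is non-zero. We write $M_\sigma$ for $M$ cut along a multicurve $\sigma$, $t_\alpha$ for the Dehn twist about $\alpha$, and $\Gamma(M;3)$ for the kernel of the action of $\Gamma(M)$ on $H_1(M;\mathbb{Z}/3\mathbb{Z})$. We use the following facts (see \cite{fm}, \cite{ivanov-sub} and \cite[Sections 2 and 5]{kida-me}).
\begin{enumerate}
\item[(M1)] $\Gamma(M;3)$ is torsion-free. If a non-zero power of $g\in\Gamma(M;3)$ preserves $\sigma$, then $g$ fixes each curve of $\sigma$ and each component of $M_\sigma$.
\item[(M2)] The resulting homomorphism from the stabilizer of $\sigma$ in $\Gamma(M;3)$ to $\prod_Q\Gamma(Q)$, where $Q$ runs over the components of $M_\sigma$, has abelian kernel. If $Q$ is a pair of pants, $\Gamma(Q)$ is finite. Otherwise, the pointwise stabilizer in $\Gamma(Q)$ of a filling set of curves is finite.
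\item[(M3)] $gt_\alpha g^{-1}=t_{g\alpha}$ and $i(t_\beta^n\alpha,\alpha)=|n|\,i(\alpha,\beta)^2$. If $\alpha$ and $\beta$ cross, then high powers of $t_\alpha$ and $t_\beta$ freely generate a free group.
\end{enumerate}

For a set $A$ of curves, let $A^\perp$ be the set of curves crossing no curve of $A$. We call $W$ \emph{closed} if $W=W^{\perp\perp}$, and then put $\partial W=W\cap W^\perp$ and $W^\circ=W\setminus\partial W$.

These sets are described by subsurfaces. The subsurface filled by $A$ is already filled by a finite subset $A_0$, and $A^\perp=A_0^\perp$. In particular, there are countably many closed sets. For $W=A^{\perp\perp}$, the set $\partial W$ is the multicurve of essential boundary curves of this subsurface. A component of $M_{\partial W}$ other than a pair of pants is either filled by curves of $A$ or contains none of them. We call it \emph{inner} or \emph{outer} accordingly. Then $W^\circ$ is the set of curves of the inner components, and $W^\perp\setminus\partial W$ is that of the outer ones. Let $\nu(W)$ be the sum of $\xi(Q)$ over the inner components. It is the largest size of a multicurve in $W^\circ$, and
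\begin{equation}\label{eq-count}
\xi(M)=|\partial W|+\nu(W)+\sum_{Q\ \mathrm{outer}}\xi(Q).
\end{equation}
For a subgroup $G$ of $\Gamma(M;3)$, let $G_A$ be the pointwise stabilizer of $A$. By (M1) and (M2), we have $G_A=G_{A^{\perp\perp}}$.

\begin{lem}\label{lem-nu}
If $W'\subset W$ are closed, then $\nu(W')\leq\nu(W)$, and equality implies $W'^\circ=W^\circ$.
\end{lem}

\begin{proof}
The set $W^\circ$ consists of the curves of $W$ crossing some curve of $W$. Hence $W'^\circ\subset W^\circ$, which gives the inequality. In case of equality, a largest multicurve in $W'^\circ$ cannot be enlarged within $W^\circ$, so $\partial W'\subset\partial W$. No curve of an inner component for $W'$ belongs to $\partial W$, so this component is also an inner component for $W$. Since $\nu(W')=\nu(W)$, there are no others.
\end{proof}

Let $Q$ be connected with $\kappa(Q)\geq0$. The compact metrizable space $\PMF(Q)$ of projective measured foliations contains the curves of $Q$. Let $\MIN(Q)$ be the Borel set of those $F$ with $i(F,c)\neq0$ for all curves $c$. Let $\partial C(Q)$ be the Gromov boundary of the curve complex, or of the Farey graph if $\kappa(Q)=0$. We need two more facts (see \cite{kla} and \cite[Chapter 3]{kida-mem}).
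\begin{enumerate}
\item[(M4)] There is an equivariant continuous map $\MIN(Q)\to\partial C(Q)$. If $F\in\MIN(Q)$ and $i(F,F')=0$, then $F'$ lies in $\MIN(Q)$ and has the same image as $F$.
\item[(M5)] If curves $c_n$, $c_n'$ converge to $F\in\MIN(Q)$, $F'\in\PMF(Q)$, respectively, and $i(c_n,c_n')$ is bounded, then $i(F,F')=0$.
\end{enumerate}
The latter is the continuity of $i$, since the lengths of the $c_n$ tend to infinity.

A standard Borel $L$-space $Y$ is \emph{universally amenable} if for each finite measure $\omega$ on $Y$ there are Borel maps $\mu_m\colon Y\to\mathrm{Prob}(L)$ such that
\begin{equation}\label{eq-amen}
\|l\mu_m(y)-\mu_m(ly)\|_1\to0\quad\text{for all }l\in L\text{ and }\omega\text{-a.e.\ }y.
\end{equation}
Equivalently, the action is amenable for every quasi-invariant measure. This property passes to subgroups, to products of actions, and to pull-backs under homomorphisms with amenable kernel \cite{adr}. Kida \cite[Chapter 3]{kida-mem} proved that the $\Gamma(Q)$-space $\partial C(Q)$ is universally amenable. Together with (M2), this gives:

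\begin{lem}\label{lem-amen}
Let $G\leq\Gamma(M;3)$ and let $W$ be closed, with outer components $Q_1,\dots,Q_n$. Then $\prod_i\partial C(Q_i)$ is a universally amenable $G_W$-space. For $n=0$, the product is a point.
\end{lem}

\subsection{The automorphism group of the curve complex}\label{subsec-aut}

For connected $M$, the homomorphism $\Gamma(M)\to\Aut(C(M))$ has finite kernel and image of finite index \cite{ivanov-aut}, \cite{kork}, \cite{luo}. The same follows for disconnected $M$, because an automorphism permutes the connected components of the crossing relation, and these are the sets of curves of the components of $M$. We regard $\Gamma(M;3)$ as a finite index subgroup of $\Aut(C)$.

\begin{lem}\label{lem-icc}
Each $k\in\Aut(C)\setminus\{e\}$ has infinitely many conjugates under any finite index subgroup.
\end{lem}

\begin{proof}
Otherwise $k$ commutes with a non-zero power of each $t_\alpha$, and so preserves its fixed set $\alpha^\perp$. As $\partial(\alpha^\perp)=\{\alpha\}$, we get $k\alpha=\alpha$ for all $\alpha$.
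\end{proof}

Put $\Lk(\sigma)=\sigma^\perp\setminus\sigma$, and let $\cP$ be the graph $C(M_{0,5})$. The following facts are in \cite{kork} and \cite{luo}. The graph $\cP$ is connected, has no cycles of length $3$ or $4$, and is isomorphic to $C(M_{1,2})$. Two vertices $x$, $y$ of $\cP$ are non-consecutive vertices of a $5$-cycle if and only if $i(x,y)=2$. For each vertex $b$ of $\cP$, the relation $i(x,y)=2$ makes $\Lk(b)$ a Farey graph.

If $|\sigma|=\xi(M)-2$, then $\Lk(\sigma)$ is therefore either a complete bipartite graph or a copy of $\cP$. Any two pants decompositions of $M$ are joined by a sequence of moves, each replacing a single curve \cite{ht}.

\subsection{Couplings and their traces}\label{subsec-coup}

Let a discrete group $L$ act on $(\cA,\Tr)$ with a fundamental domain $q$. On the fixed point algebra $\cA^L$, put $\Tr_L(x)=\Tr(qxq)$ for $x\geq0$. For another fundamental domain $q'$ and $x\in\cA^L$, we have
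\[\|qx\|_2^2=\sum_l\|qx\,l(q')\|_2^2=\sum_l\|l^{-1}(q)xq'\|_2^2=\|xq'\|_2^2.\]
So $\Tr_L$ is a faithful normal trace, independent of $q$. It is thus preserved by any trace-preserving action commuting with $L$. We write $\|x\|_L=\Tr_L(x^*x)^{1/2}$.

Now let $G$ have a fundamental domain $p$ of finite trace. Put $p_g=g(p)$ and $p_D=\sum_{g\in D}p_g$. For $L\leq G$ we have $\Tr_L(x)=\sum_{g\in L\backslash G}\Tr(p_gxp_g)$. In particular, $\Tr_L(p_D)<\infty$ if $D$ is a finite union of cosets $Lg$, and $\Tr_G$ is finite. For $L'\leq L$ and positive $x\in\cA^{L'}$, the same formula gives
\begin{equation}\label{eq-unfold}
\Tr_{L'}(x)=\Tr_L\Bigl(\sum_{l\in L/L'}l(x)\Bigr)
\end{equation}
whenever the sum is bounded.

\begin{lem}\label{lem-kap}
Let $p$, $p'$ be fundamental domains of finite trace for $G$. Then $1$ is a strong limit of contractions of the form $a=\sum_{f\in F}a_f$, where $F\subset G$ is finite, $a_f\in\cA^G$, and $p_ga_f=a_fp'_{gf}$ for all $g\in G$.
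\end{lem}

\begin{proof}
Consider $M_2(\cA)$ with the fundamental domain $q=\mathrm{diag}(p,p')$. Say that $x\in M_2(\cA^G)$ has degree $f$ if $q_gx=xq_{gf}$ for all $g$. Such elements span a unital $*$-algebra. Any $x\in M_2(\cA^G)$ is the $\|\cdot\|_G$-convergent sum of the elements $\sum_gq_gxq_{gf}$ of degree $f$, so this algebra is weakly dense. Apply Kaplansky's density theorem to the matrix unit $e_{12}$ and take $(1,2)$-entries.
\end{proof}

Couplings are composed as in \cite{ipr}. For $i=1,2$, let $\Gamma_i\times\Lambda$ act on $(\cA_i,\Tr)$, with fundamental domains $p_i$ for $\Gamma_i$ and $r_i$ for $\Lambda$. Then $\Gamma_1\times\Gamma_2$ acts on $((\cA_1\ot\cA_2)^\Lambda,\Tr_\Lambda)$. The projections $\sum_\lambda\lambda(p_1\otimes r_2)$ and $\sum_\lambda\lambda(r_1\otimes p_2)$ are fundamental domains for $\Gamma_1$ and $\Gamma_2$, with respective traces
\begin{equation}\label{eq-comp}
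\Tr(p_1)\Tr(r_2)\quad\text{and}\quad\Tr(r_1)\Tr(p_2).
\end{equation}

\section{Curves fixed by an abelian subgroup}\label{sec-fix}

\begin{assumption}
In this section and the next, we work under the following assumption $(\star)$. The surfaces $M_1$, $M_2$ have higher complexity, $\Gamma\leq\Gamma(M_1;3)$ and $G\leq\Gamma(M_2;3)$ have finite index, and $\cA$ is a coupling from $\Gamma$ to $G$. We fix a fundamental domain $p$ for $G$. Closed sets are sets of curves of $M_2$.
\end{assumption}

\subsection{The fixed subsurface}

Let $H\leq\Gamma$ be abelian. For $L\leq G$, let $z_H(L)$ be the supremum of the projections in $\cA^{H\times L}$ on which $\Tr_L$ is finite. This is the analogue for couplings of the support of Popa's intertwining \cite{popa}; compare \cite[Section 4]{hpv}. It is the largest central projection of $\cA^{H\times L}$ under which $\Tr_L$ is semifinite on that algebra. Thus it dominates the support of every positive element of $\cA^{H\times L}$ with finite trace, and each projection of $\cA^{H\times L}$ under it is an increasing limit of projections of $\cA^{H\times L}$ with finite trace. Clearly
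\begin{equation}\label{eq-z}
(\gamma,g)(z_H(L))=z_{\gamma H\gamma^{-1}}(gLg^{-1}),\qquad z_K(L)\leq z_H(L)\ \text{ if }H\leq K.
\end{equation}
Fix an invariant mean on $H$. For $f\in\ell^\infty(G)$, let $\Phi(f)$ be the weak$^*$ mean over $h\in H$ of $h(\sum_gf(g)p_g)$. The map $\Phi\colon\ell^\infty(G)\to\cA^H$ is unital, completely positive and $G$-equivariant.

\begin{lem}\label{lem-z}
We have $z_H(L)=\sup_D\Phi(1_D)$, where $D$ runs over finite unions of cosets $Lg$. The projection $z_H(L)$ commutes with the range of $\Phi$, and $z_H(L)z_H(L')=z_H(L\cap L')$ for all $L,L'\leq G$.
\end{lem}

\begin{proof}
Let $y$ be the supremum. By lower semicontinuity, $\Tr_L(\Phi(1_D))\leq\Tr_L(p_D)<\infty$, so $y\leq z_H(L)$. If $b\in\cA^{H\times L}$ is a projection with $\Tr_L(b)<\infty$, then
\[\Tr_L(b\Phi(1_D))=\Tr_L(bp_D)\to\Tr_L(b).\]
Hence $by=b$, and so $y=z_H(L)$.

Extend $\Phi$ normally to the abelian algebra $\ell^\infty(G)^{**}$, and let $q_L=\sup_D1_D$ there. The intersection of two cosets $Lg$, $L'g'$ is empty or a coset of $L\cap L'$, so $q_Lq_{L'}=q_{L\cap L'}$. Since $\Phi(q_L)=z_H(L)$ is a projection, $q_L$ lies in the multiplicative domain of $\Phi$. The remaining assertions follow.
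\end{proof}

As $c$ runs over the curves of $M_2$, the commuting projections $z_H(G_c)$ define a projection-valued measure on the space of sets $W$ of curves, in which $z_H(G_c)$ is the event $\{c\in W\}$. For finite $A$ and $c\in A^{\perp\perp}$, Lemma \ref{lem-z} gives $\prod_{a\in A}z_H(G_a)=z_H(G_A)\leq z_H(G_c)$. The measure is therefore carried by the countable family of closed sets. We denote its value at $W$ by $Z_H(W)$. Thus
\[\sum_WZ_H(W)=1,\qquad z_H(G_W)=\sum_{W'\supset W}Z_H(W'),\]
and $(\gamma,g)(Z_H(W))=Z_{\gamma H\gamma^{-1}}(gW)$. If $N_W$ is the setwise stabilizer of $W$ in $G$, then \eqref{eq-unfold} yields
\begin{equation}\label{eq-finite}
\Tr_{N_W}(Z_H(W))\leq\Tr(p)<\infty.
\end{equation}

\begin{lem}\label{lem-commute}
Let $H,K\leq\Gamma$ be commuting abelian subgroups. Then $Z_H(W)$ commutes with $Z_K(W')$. If their product is non-zero, then $\partial W\subset W'$, and if in addition $H\leq K$, then $W'\subset W$.
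\end{lem}

\begin{proof}
The projection $Z=Z_H(W)$ is fixed by $K\times N_W$, so $Z\leq z_K(N_W)$ by \eqref{eq-finite}. Hence $Zz_K(G_c)=Zz_K(N_W\cap G_c)$ for each curve $c$. This element is self-adjoint, since $z_K(N_W\cap G_c)$ is central in an algebra containing $Z$. This proves the commutation. If $c\in\partial W$, then $N_W\leq G_c$ by (M1), so $Z\leq z_K(G_c)$. The last assertion follows from \eqref{eq-z}.
\end{proof}

\subsection{A measure on the boundary}

An \emph{$\cA$-valued measure} is a weakly countably additive map from Borel sets to positive elements of $\cA$. The next proposition combines Kida's use of $\PMF$ with the averaging in Ozawa's proof of solidity \cite{ozawa}.

\begin{prop}\label{prop-bdry}
Let $H\leq\Gamma$ be abelian, and let $W$ be closed, with outer components $Q_1,\dots,Q_n$. Then $Y=\prod_i\partial C(Q_i)$ carries a $G_W$-equivariant $\cA$-valued measure of total mass $Z_H(W)$, all of whose values are fixed by the centralizer of $H$ in $\Gamma$.
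\end{prop}

\begin{proof}
We may assume $n\geq1$. Put $Z=Z_H(W)$, $L=G_W$, $X=\prod_i\PMF(Q_i)$ and $X_0=\prod_i\MIN(Q_i)$. Let $\pi\colon X_0\to Y$ be given by (M4). Using representatives of $L\backslash G$, choose an $L$-equivariant map $o\colon G\to X$ whose values are tuples of curves. By Lemma \ref{lem-z}, the map $f\mapsto Z\Phi(f\circ o)$ on continuous functions is positive. It defines an $L$-equivariant $\cA^H$-valued measure $\Psi$ on $X$ of total mass $Z$. We show that $\pi_*\Psi$ is the required measure.

\emph{Step 1: $\Psi$ is carried by $X_0$.} If $F\in\PMF(Q_i)\setminus\MIN(Q_i)$, the curves $c$ of $Q_i$ with $i(F,c)=0$ form a non-empty set which does not fill $Q_i$. The boundary of the subsurface they fill gives a non-empty multicurve $\tau(F)$ of $Q_i$, and $F\mapsto\tau(F)$ is Borel and equivariant. So $X\setminus X_0$ is covered by the countably many sets
\[X_{i,\tau}=\{x\in X:x_i\notin\MIN(Q_i),\ \tau(x_i)=\tau\}.\]
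Let $L'$ be the stabilizer of $\tau$ in $L$ and let $c\in\tau$, so that $L'\leq G_c$. Take a projection $b\leq Z$ in $\cA^{H\times L}$ with $\Tr_L(b)<\infty$, and put $y=b\Psi(X_{i,\tau})b$. Then $y\in\cA^{H\times L'}$, and $\Tr_{L'}(y)\leq\Tr_L(b)$ by \eqref{eq-unfold}. Hence $y$ is supported under $z_H(L')\leq z_H(G_c)$. But $Zz_H(G_c)=0$ because $c\notin W$. Thus $y=0$. Since $Z\leq z_H(L)$, we can let $b$ increase to $Z$, and we get $\Psi(X_{i,\tau})=0$.

\emph{Step 2: invariance.} Let $k\in\Gamma$ centralize $H$ and let $\eta\in ZL^2(\cA)$. Note that $k$ fixes $Z$ and $z_H(L)$. Define finitely additive measures on $G$ by
\[m(D)=\langle\Phi(1_D)\eta,\eta\rangle,\qquad m'(D)=\langle k(\Phi(1_D))\eta,\eta\rangle,\]
and Borel measures on $X$ by $\omega=\langle\Psi(\cdot)\eta,\eta\rangle$ and $\omega'=\langle k(\Psi(\cdot))\eta,\eta\rangle$. Both $\omega$ and $\omega'$ are carried by $X_0$ and have mass $\|\eta\|^2$.

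Fix $\varepsilon>0$ and put $p'=k(p)$. Lemma \ref{lem-kap} gives a contraction $a\in\cA^G$ and a finite set $F\subset G$ such that $p'_Da=p'_Dap_{DF}$ for all $D\subset G$, with $\|1-a\|_G$ as small as we wish. The norm $\|\cdot\|_G$ is $H$-invariant and defines the strong topology on bounded subsets of $\cA^G$. We can therefore arrange that $\|h(1-a)\eta\|<\varepsilon$ for all $h\in H$. Then $\|h(p'_D)\eta\|\leq\|h(p_{DF})\eta\|+\varepsilon$. Taking quadratic means over $H$, we obtain
\begin{equation}\label{eq-mm}
m'(D)^{1/2}\leq m(DF)^{1/2}+\varepsilon\qquad(D\subset G).
\end{equation}
By Lemma \ref{lem-z}, there is also a finite union $B$ of cosets $Lg$ with $m'(G\setminus B)<\varepsilon$.

Let $A\subset X_0$ be compact. Let $\hat A$ be the compact set of those $x'\in X$ for which some $x\in A$ satisfies $i(x_j,x'_j)=0$ for all $j$. For each open set $O\supset\hat A$, we claim that there is an open set $O'\supset A$ with
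\[(B\cap o^{-1}(O'))F\subset o^{-1}(O).\]
If not, passing to subsequences gives $g\in G$, $f\in F$ and $l_s\in L$ with $l_so(g)\to x\in A$ and $l_so(gf)\to x'\notin O$. The intersection numbers of corresponding coordinates do not depend on $s$. So $x'\in\hat A$ by (M5), a contradiction. The claim and \eqref{eq-mm} give
\[\omega'(A)\leq m'(o^{-1}(O'))\leq\varepsilon+\bigl(m(o^{-1}(O))^{1/2}+\varepsilon\bigr)^2\leq\varepsilon+\bigl(\omega(\overline O)^{1/2}+\varepsilon\bigr)^2.\]
As $\varepsilon$ and $O$ are arbitrary, $\omega'(A)\leq\omega(\hat A)$. By (M4), $\hat A\subset\pi^{-1}(\pi(A))$. Inner regularity now gives $\pi_*\omega'\leq\pi_*\omega$, and equality holds because the masses agree. Since $\eta$ was arbitrary, $k$ fixes the values of $\pi_*\Psi$.
\end{proof}

\subsection{Free subgroups}

For abelian $\cA$, one would now conclude that a certain groupoid is amenable. The following substitute needs no commutation between the measure and the fundamental domains.

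\begin{prop}\label{prop-free}
Let $L\leq G$. Let $\Psi$ be an equivariant $\cA$-valued measure on a universally amenable $L$-space $Y$, whose total mass is a projection $Z$. Suppose that $s,t\in\Gamma$ freely generate a free group and fix all values of $\Psi$. If $b,b'\leq Z$ are projections in $\cA^L$ with finite $\Tr_L$ such that $s(b)=b$ and $t(b')=b'$, then $bb'=0$.
\end{prop}

\begin{proof}
Fix $n$ and put $k_j=s^jt^j$ for $1\leq j\leq n$.

\emph{Step 1: a norm estimate.} For contractions $a_j\in\cA$, define $T_j$ on $L^2(\cA)$ by $T_j\eta=a_jk_j(\eta)$. We claim that
\begin{equation}\label{eq-hp}
\|T_1+\dots+T_n\|\leq2\sqrt n.
\end{equation}
The argument is that of Haagerup-Pisier \cite{hp}. The group $\langle s,t\rangle$ has a fundamental domain $r$ in $\cA$. For $A\subset\langle s,t\rangle$, let $R(A)$ be right multiplication by $\sum_{w\in A}w(r)$, so that $T_jR(A)=R(k_jA)T_j$. Let $A_j$, resp.\ $B_j$, be the set of reduced words whose first syllable is exactly $s^j$, resp.\ $t^{-j}$. Then $k_j$ maps the complement of $B_j$ into $A_j$, so
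\[T_j=T_jR(B_j)+R(A_j)T_j(1-R(B_j)).\]
The $A_j$ are pairwise disjoint, and so are the $B_j$. This proves \eqref{eq-hp}.

Let $\mathcal K$ be the Stinespring space of right multiplication by $\Psi$. It is generated by vectors $\eta\otimes f$, with $\eta\in L^2(\cA)$ and $f$ a bounded Borel function on $Y$, and
\[\langle\eta\otimes f,\eta'\otimes f'\rangle=\langle\eta\Psi(f\overline{f'}),\eta'\rangle.\]
An operator $T$ commuting with right multiplication by all values of $\Psi$ induces an operator $T\otimes1$ on $\mathcal K$ of norm at most $\|T\|$. This applies to left multiplications and to $\sum_jT_j$. We have $\|\eta\otimes f\|^2=\int|f|^2d\omega_\eta$, where $\omega_\eta=\langle\eta\Psi(\cdot),\eta\rangle$, and $\omega_{l(\eta)}=l_*\omega_\eta$ for $l\in L$.

\emph{Step 2: isometries into $\mathcal K$.} Let $\mathcal E$ be the space of $x\in\cA^L$ with $x=xZ$ and $\|x\|_L<\infty$. Fix a set $G_0$ of representatives of $L\backslash G$. Given a Borel map $\mu\colon Y\to\mathrm{Prob}(L)$, define unit vectors in $\ell^2(L)$ by
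\[\zeta_{lg}(y)=(l\mu(l^{-1}y))^{1/2}\qquad(l\in L,\ g\in G_0).\]
Put $\phi_g(y)=\zeta_g(y)(e)$ for $g\in G$. Then $\phi_{lg}(ly)=\zeta_g(y)(l^{-1})$ for all $g\in G$ and $l\in L$. For any fundamental domain $q$ for $G$, set
\[V_q(x)=\sum_{g\in G}q_gx\otimes\phi_g\qquad(x\in\mathcal E).\]
The terms are orthogonal, and
\[\|V_q(x)\|^2=\sum_{g\in G_0}\int\|\zeta_g(y)\|^2\,d\omega_{q_gx}(y)=\sum_{g\in G_0}\|q_gx\|_2^2=\|x\|_L^2.\]
So $V_q$ is a linear isometry. Moreover, $(k_j\otimes1)V_p(x)=V_{k_j(p)}(k_j(x))$.

Let $a\in\cA^G$ and $f\in G$ satisfy $p_ga=aq_{gf}$ for all $g$. Then $V_p(ax)-(a\otimes1)V_q(x)$ is the orthogonal sum of the vectors $aq_{gf}x\otimes(\phi_g-\phi_{gf})$. Hence
\begin{equation}\label{eq-err}
\|V_p(ax)-(a\otimes1)V_q(x)\|^2\leq\|a\|^2\sum_{g\in G_0}\int\|\zeta_g(y)-\zeta_{gf}(y)\|^2\,d\omega_{q_{gf}x}(y).
\end{equation}
The measures on the right do not depend on $\mu$, and their masses add up to $\|x\|_L^2$. If $gf\in lG_0$, the integrand is at most $\|l^{-1}\mu(y)-\mu(l^{-1}y)\|_1\leq2$. By \eqref{eq-amen} and dominated convergence, one choice of $\mu$ makes \eqref{eq-err} arbitrarily small for any finitely many given quadruples $(q,a,f,x)$.

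\emph{Step 3: conclusion.} Let $\varepsilon>0$ and $x_j=k_j(b')\in\mathcal E$. Apply Lemma \ref{lem-kap} to $p$ and $k_j(p)$ to get contractions $a_j$ with $\|a_jx_j-x_j\|_L<\varepsilon$. By Step 2, we can then choose $\mu$ so that for every $j$, the vector $V_p(a_jx_j)$ is within $\varepsilon$ of
\[(a_j\otimes1)V_{k_j(p)}(x_j)=(T_j\otimes1)V_p(b').\]
By \eqref{eq-hp}, $\|\sum_jx_j\|_L\leq2\sqrt n\|b'\|_L+2n\varepsilon$, and we let $\varepsilon\to0$. On the other hand, $\Tr_L(bx_j)=\Tr_L(bb')$ for each $j$. So $n\Tr_L(bb')\leq2\sqrt n\|b\|_L\|b'\|_L$ for all $n$, and $bb'=0$.
\end{proof}

\section{Characterization of Dehn twists}\label{sec-dehn}

For a multicurve $\sigma$ of $M_1$, let $D_\sigma=\Gamma\cap\langle t_\alpha:\alpha\in\sigma\rangle$. We abbreviate $z_{D_\sigma}$, $Z_{D_\sigma}$ to $z_\sigma$, $Z_\sigma$, and write $\alpha$ for $\{\alpha\}$.

\begin{lem}\label{lem-drop}
Under the assumption $(\star)$, if $\alpha\in\Lk(\sigma)$ and $W$ is closed, then $Z_\sigma(W)z_\alpha(G_W)=0$.
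\end{lem}

\begin{proof}
Put $L=G_W$ and $e_\alpha=Z_\sigma(W)z_\alpha(L)$, and suppose that $e_\alpha\neq0$. By Lemma \ref{lem-commute}, $e_\alpha$ is a projection. It is fixed by $D_\alpha\times N_W$, since $N_W$ normalizes $L$. Choose $\beta\in\Lk(\sigma)$ crossing $\alpha$, and $\gamma\in D_\beta\setminus\{e\}$. The projections $e_{\gamma^n\alpha}=\gamma^n(e_\alpha)$ lie under $Z_\sigma(W)$ and have the same positive value of $\Tr_{N_W}$. By \eqref{eq-finite}, they are not pairwise orthogonal. Hence $e_\alpha e_{\alpha'}\neq0$ for some $\alpha'=\gamma^n\alpha$ with $n\neq0$.

Since $e_\alpha\leq z_\alpha(L)$ and $e_{\alpha'}\leq z_{\alpha'}(L)$, there are projections $b\leq e_\alpha$ and $b'\leq e_{\alpha'}$ in $\cA^L$ with finite $\Tr_L$, fixed by $D_\alpha$ and $D_{\alpha'}$ respectively, such that $bb'\neq0$. By (M3), $\alpha$ and $\alpha'$ cross, and some $s\in D_\alpha$, $t\in D_{\alpha'}$ freely generate a free group. Both centralize $D_\sigma$. Lemma \ref{lem-amen} and Propositions \ref{prop-bdry} and \ref{prop-free} give $bb'=0$, a contradiction.
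\end{proof}

\begin{prop}\label{prop-P}
Under the assumption $(\star)$, suppose that $\xi(M_2)\leq\xi(M_1)$. Then $\xi(M_2)=\xi(M_1)$. For curves $\alpha$ of $M_1$ and $c$ of $M_2$, the projections $P(\alpha,c)=Z_\alpha(c^\perp)$ satisfy:
\begin{enumerate}
\item[(i)] $\sum_cP(\alpha,c)=1$ and $(\gamma,g)(P(\alpha,c))=P(\gamma\alpha,gc)$;
\item[(ii)] $P(\alpha,c)P(\beta,c)=0$ if $\alpha\neq\beta$;
\item[(iii)] if $\alpha$, $\beta$ are adjacent, then $P(\alpha,c)$ and $P(\beta,d)$ commute, and their product is zero unless $c$, $d$ are adjacent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_\alpha(W)\neq0$. Extend $\alpha=\alpha_1$ to a pants decomposition $\{\alpha_1,\dots,\alpha_n\}$, where $n=\xi(M_1)$, and put $\sigma_k=\{\alpha_1,\dots,\alpha_k\}$ for $0\leq k\leq n$. By Lemma \ref{lem-commute}, there are closed sets $W_k$ with $W_1=W$ and $\prod_kZ_{\sigma_k}(W_k)\neq0$, and they satisfy $\partial W_{k-1}\subset W_k\subset W_{k-1}$. Since $Z_{\sigma_k}(W_k)\leq z_{\alpha_k}(G_{W_k})$, Lemma \ref{lem-drop} shows that $W_k\neq W_{k-1}$. Hence $W_k^\circ\neq W_{k-1}^\circ$, and Lemma \ref{lem-nu} gives
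\[n\geq\xi(M_2)\geq\nu(W_0)>\nu(W_1)>\dots>\nu(W_n)\geq0.\]
Thus $\xi(M_2)=n$ and $\nu(W)=n-1$. If $\partial W$ were empty, then by \eqref{eq-count} some component of $M_2$ would have $\xi=1$, which is excluded. So $\partial W$ is a single curve $c$ and there is no outer component. This means that $W=c^\perp$, and (i) follows.

If $\alpha$, $\beta$ are adjacent, then (ii) follows from Lemma \ref{lem-drop}, because $P(\beta,c)\leq z_\beta(G_{c^\perp})$. Together with Lemma \ref{lem-commute}, this also proves (iii). If $\alpha$, $\beta$ cross, put $L=G_{c^\perp}$. By Lemma \ref{lem-amen}, Proposition \ref{prop-free} applies with $Y$ a point, $Z=1$ and suitable $s\in D_\alpha$, $t\in D_\beta$. It yields $z_\alpha(L)z_\beta(L)=0$, which completes the proof of (ii).
\end{proof}

\section{An equivariant partition from a coupling}\label{sec-part}

We borrow some language from the theory of quantum symmetries of graphs (see \cite{bbc}).

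\begin{defn}
Let $X$, $X'$ be countable graphs. A \emph{quantum embedding} $X\to X'$ is a family of projections $P(a,c)$ on a non-zero Hilbert space, indexed by vertices $a$ of $X$ and $c$ of $X'$, such that $\sum_cP(a,c)=1$ for each $a$, $P(a,c)P(b,c)=0$ for $a\neq b$, and $P(a,c)P(b,d)=0$ whenever $a\sim b$ and $c\not\sim d$. Here $\sim$ denotes adjacency. The \emph{row} of $a$ is the abelian von Neumann algebra generated by the projections $P(a,c)$. We call $P$ \emph{classical} if all rows commute.
\end{defn}

Commuting rows can be treated as random variables $\varphi(a)$, with $P(a,c)$ the event $\{\varphi(a)=c\}$. A classical $P$ is thus a projection-valued measure on the space of injective graph homomorphisms $\varphi\colon X\to X'$. For general $P$, we note the following: if $a$, $b$ are joined by a walk of length $n$ and $P(a,c)P(b,d)\neq0$, then $c$, $d$ are joined by a walk of length $n$. To see this, insert $1=\sum_fP(x,f)$ for each intermediate vertex $x$.

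\begin{lem}\label{lem-farey}
A quantum embedding of the Farey graph into itself is classical, and $\varphi$ is an automorphism. The rows of the vertices of any triangle generate all the rows.
\end{lem}

\begin{proof}
Fix vertices $b$, $d$, put $E=P(b,d)$, and let $v=Ev$ be a vector. Let $a\sim b$, and let $a'$, $a''$ be the two common neighbors of $a$ and $b$. The operators $R_f=P(a',f)+P(a'',f)$ are projections with $\sum_fR_f=2$. The vectors $v(c,f)=P(a,c)R_fv$ therefore satisfy
\[\sum_{c,f}\|v(c,f)\|^2=2\|v\|^2,\qquad\sum_fv(c,f)=2P(a,c)v,\]
and they vanish unless $f$ is a common neighbor of $c$ and $d$. If $c\sim d$, there are exactly two such $f$. So $\sum_f\|v(c,f)\|^2\geq2\|P(a,c)v\|^2$, with equality only if both vectors equal $P(a,c)v$. Summed over $c\sim d$, the right hand sides already give $2\|v\|^2$. Hence $v(c,f)=P(a,c)v$ if $\{c,d,f\}$ is a triangle, and $v(c,f)=0$ otherwise.

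List the neighbors of $b$ and of $d$ in their natural order as $(a_i)_{i\in\mathbb Z}$ and $(c_j)_{j\in\mathbb Z}$, and put $w_{i,j}=(1-E)P(a_i,c_j)v$. Take $a=a_i$ and $f=c_j$ above, sum over $c$, and apply $1-E$. We obtain the discrete wave equation
\[w_{i-1,j}+w_{i+1,j}=w_{i,j-1}+w_{i,j+1}.\]
Adding its instances at the points $(i+m-m',j+m+m'+1)$ with $0\leq m,m'\leq2$ gives
\begin{equation}\label{eq-wave}
w_{i,j}=w_{i+3,j+3}+w_{i-3,j+3}-w_{i,j+6}.
\end{equation}
If $|j-j'|\geq3$, then $d$ is the only common neighbor of $c_j$ and $c_{j'}$, as one sees by taking $d=\infty$ and $c_j=j$. Since $1-E=\sum_{f\neq d}P(b,f)$, it follows that $P(a_{i'},c_{j'})(1-E)P(a_i,c_j)=0$, and so $w_{i,j}\perp w_{i',j'}$ for all $i$, $i'$. The two sides of \eqref{eq-wave} are thus orthogonal, and $w_{i,j}=0$. This shows that rows of adjacent vertices commute.

Let $c\sim d$ have common neighbors $f$, $f'$. On the range of $P(a,c)P(b,d)$, the rows of $a'$ and $a''$ are supported on $\{f,f'\}$, and orthogonality forces $P(a'',f)=P(a',f')$. So the row of $a''$ lies in the algebra generated by the rows of $a$, $b$ and $a'$. Passing from triangle to triangle, we see that all rows lie in this abelian algebra. In the same way, an injective endomorphism of the Farey graph reaches every triangle.
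\end{proof}

\begin{lem}\label{lem-pent}
Let $P$ be a quantum embedding $\cP\to\cP$ in which rows of adjacent vertices commute. Then $P$ is classical, and $\varphi(\Lk(b))=\Lk(\varphi(b))$ for every $b$. For any edge $\{a,b\}$, the rows of $\Lk(a)\cup\Lk(b)$ generate all the rows.
\end{lem}

\begin{proof}
Suppose that $i(x,y)=2$ and $P(x,c)P(y,d)\neq0$. Then $c$ and $d$ are joined by walks of lengths $2$ and $3$. As $\cP$ has no triangles, these walks form a $5$-cycle, so $i(c,d)=2$. Consequently, on the range of each non-zero $P(b,d)$ we get a quantum embedding of Farey graphs $\Lk(b)\to\Lk(d)$. By Lemma \ref{lem-farey}, the rows of $\Lk(b)$ commute, and they lie in the algebra generated by the rows of $b$ and of any Farey triangle in $\Lk(b)$. The same lemma gives $\varphi(\Lk(b))=\Lk(\varphi(b))$. In particular, the rows of $x$ and $y$ commute whenever $i(x,y)=2$.

For an edge $\{a,b\}$, let $\cB_{a,b}$ be generated by the rows of $\Lk(a)\cup\Lk(b)$. Let $y\in\Lk(b)$ satisfy $i(a,y)=2$. View the boundary components as punctures $1,\dots,5$, and represent each curve by the arc joining the two punctures which it encloses. Adjacent curves correspond to disjoint arcs, and $i=2$ corresponds to arcs meeting only in one common endpoint. We may write $b=12$, $y=34$, $a=45$. Choose arcs $x=13$, $x'=23$, $y'=35$ so that $b,x,x'$ and $a,y,y'$ bound two triangles meeting only at $3$. These triples are Farey triangles in $\Lk(a)$ and $\Lk(b)$, respectively. Any two of the six curves have intersection number $0$ or $2$. Hence $\cB_{a,b}$ is abelian.

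Let $z=25$ close up the path formed by $b,x,y,a$ to a circle. The half twist about $b$ in the appropriate direction fixes $y$ and sends $x$ to $x'$. Let $z'$ be the image of $z$ under it. Then $\{b,z,z'\}$ is a Farey triangle in $\Lk(y)$. The rows of $x$, $y$, $z$ commute, and $\varphi(z)$ is the unique common neighbor of $\varphi(x)$ and $\varphi(y)$, because $\cP$ has no $4$-cycles. So the row of $z$ lies in $\cB_{a,b}$. The same holds for $z'$, using $x'$. Thus $\cB_{y,b}\subset\cB_{a,b}$. Any edge of $\cP$ is reached from $\{a,b\}$ by such moves, so $\cB_{a,b}$ contains all the rows.
\end{proof}

\begin{thm}\label{thm-quantum}
Let $M_1$, $M_2$ have higher complexity and $\xi(M_1)=\xi(M_2)$. Let $P$ be a quantum embedding between the $1$-skeleta of $C(M_1)$ and $C(M_2)$ in which rows of adjacent vertices commute. Then $P$ is classical, and it is carried by the isomorphisms $C(M_1)\to C(M_2)$.
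\end{thm}

\begin{proof}
Put $n=\xi(M_1)$, and let $\cB(\sigma)$ be generated by the rows of $\sigma^\perp$. We claim that if $|\sigma|=n-2$ and $\{a,b\}$ is an edge of $\Lk(\sigma)$, then
\begin{equation}\label{eq-B}
\cB(\sigma)\ \text{is abelian, and}\quad\cB(\sigma)=\cB(\sigma\cup a)\vee\cB(\sigma\cup b).
\end{equation}
Suppose first that $\Lk(\sigma)\simeq\cP$. The rows of $\sigma$ are central in $\cB(\sigma)$. On each atom of the algebra they generate, $\varphi(\sigma)$ is a fixed multicurve $\tau$ with $n-2$ curves, and $P$ restricts to a quantum embedding $\Lk(\sigma)\to\Lk(\tau)$. The graph $\Lk(\tau)$ then has a closed walk of length $5$, so it is a copy of $\cP$. Lemma \ref{lem-pent} gives \eqref{eq-B}.

Next let $|\sigma'|=n-1$. Exactly one component $Q$ of $(M_1)_{\sigma'}$ is not a pair of pants. Since $M_1$ has higher complexity, some curve of $\sigma'$ borders $Q$. Deleting it leaves a multicurve with link $\cP$. By the case just treated, $\cB(\sigma')$ is abelian and
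\begin{equation}\label{eq-onto}
\varphi(\Lk(\sigma'))=\Lk(\varphi(\sigma')).
\end{equation}
If $\Lk(\sigma)$ is complete bipartite, its sides are $\Lk(\sigma\cup a)$ and $\Lk(\sigma\cup b)$. So \eqref{eq-B} follows in this case too.

For a pants decomposition $\Pi$, put $\mathcal D(\Pi)=\bigvee_{a\in\Pi}\cB(\Pi\setminus a)$. By \eqref{eq-B}, this algebra is abelian and contains $\cB(\Pi\setminus\{a,b\})$ for all $a,b\in\Pi$. If $\Pi'$ is obtained from $\Pi$ by replacing one curve, each $\cB(\Pi'\setminus c)$ lies in one of the latter algebras. So $\mathcal D(\Pi')\subset\mathcal D(\Pi)$. Hence $\mathcal D(\Pi)$ contains all rows, and $P$ is classical. By \eqref{eq-onto}, almost surely the set of images of pants decompositions under $\varphi$ is closed under replacing one curve. Therefore every simplex of $C(M_2)$ is the image of a simplex, and the injective map $\varphi$ is an isomorphism.
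\end{proof}

We shall need uniqueness for families of positive operators as well as for projections.

\begin{lem}\label{lem-unique}
In the notation of Theorem \ref{thm-taut}, any two families $(E_\varphi)$, $(E'_\varphi)$ of positive elements of $\cA$ satisfying \eqref{eq-equiv} are equal. If $p_i$ is a fundamental domain for $\Gamma_i$, then
\begin{equation}\label{eq-covol}
\Tr(p_2)=\sum_{\varphi\in\Gamma_2\backslash I}\Tr(E_\varphi),\qquad\Tr(p_1)=\sum_{\varphi\in I/\Gamma_1}\Tr(E_\varphi).
\end{equation}
\end{lem}

\begin{proof}
Both groups act freely on $I$. Expanding $\Tr(p_i)=\sum_\varphi\Tr(p_iE_\varphi p_i)$ along orbits gives \eqref{eq-covol}. For $k\in\Aut(C(M_1))$, put
\[m(k)=\sum_{\varphi\in\Gamma_2\backslash I}\Tr(E_\varphi E'_{\varphi k})\geq0.\]
Then $\sum_km(k)=\Tr(p_2)<\infty$, and $m$ is invariant under conjugation by $\Gamma_1$. By Lemma \ref{lem-icc}, $m(k)=0$ for $k\neq e$. So $E_\varphi E'_\psi=0$ for $\varphi\neq\psi$, and $E_\varphi=E_\varphi E'_\varphi=E'_\varphi$.
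\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-taut}]
Choose finite index normal subgroups $\Gamma$ of $\Gamma_1$ and $G$ of $\Gamma_2$ contained in $\Gamma(M_1;3)$ and $\Gamma(M_2;3)$, respectively. They satisfy $(\star)$. The set $I$ is countable. By Proposition \ref{prop-P} and Theorem \ref{thm-quantum}, the projections $E_\varphi=\prod_\alpha P(\alpha,\varphi(\alpha))$ satisfy \eqref{eq-equiv} for $\Gamma\times G$. For $\gamma_i\in\Gamma_i$, normality shows that the family $(\gamma_1,\gamma_2)^{-1}(E_{\gamma_2\varphi\gamma_1^{-1}})$ does too. Lemma \ref{lem-unique} gives equivariance under $\Gamma_1\times\Gamma_2$, as well as uniqueness. The last assertion follows from \eqref{eq-covol}, since $I/\Gamma_1$ is finite.
\end{proof}

\section{Von Neumann equivalence rigidity}\label{sec-rig}

The method of Furman \cite{furman} and Monod-Shalom \cite{ms} produces a homomorphism by freezing one variable in a self coupling. To make this possible here, we first find an invariant abelian subalgebra of the given coupling.

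\begin{proof}[Proof of Theorem \ref{thm-main}]
Condition (iii) implies measure equivalence, hence (i), and (i) clearly implies (ii). For the converses we may replace $\Gamma(M)$ by $\Gamma=\Gamma(M;3)$.

Assume (ii). Let $\cA_1$ be a coupling from $\Gamma$ to $\Lambda$ and $\cA_2$ a coupling from $\Lambda$ to $\Gamma$. The second number in \eqref{eq-comp} is finite, so their composition is a coupling from $\Gamma$ to $\Gamma$. By Theorem \ref{thm-taut}, the first number is finite too. This proves (i).

Assume (i). Let $\cA$ be a coupling with fundamental domains $p$ for $\Gamma$ and $r$ for $\Lambda$, both of finite trace. Replacing $\cA$ by the algebra generated by their translates under $\Gamma\times\Lambda$, we may assume that it has separable predual. Theorem \ref{thm-taut} gives projections $E_g\in(\cA\ot\cA)^\Lambda$, $g\in\Aut(C)$, with sum $1$ and
\[(\gamma\otimes\delta)(E_g)=E_{\gamma g\delta^{-1}}\qquad(\gamma,\delta\in\Gamma).\]
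By uniqueness, the tensor flip sends $E_g$ to $E_{g^{-1}}$.

In $\cA\ot\cA\ot\cA$, let $\cN$ be the algebra of elements fixed by the diagonal action of $\Lambda$ and by the action of $\Gamma$ on the middle factor. The projection $1\otimes p\otimes r$ is a fundamental domain for this action of $\Lambda\times\Gamma$. With the associated trace, $\cN$ is a coupling for the first and third copies of $\Gamma$. Indeed, the sums of the $\Lambda\times\Gamma$-translates of $p\otimes p\otimes r$ and of $r\otimes p\otimes p$ are fundamental domains of finite trace. In leg notation, the two families
\[E_g^{13}\qquad\text{and}\qquad\sum_{hk=g}E_h^{12}E_k^{23}E_h^{12}\]
lie in $\cN$ and satisfy \eqref{eq-equiv}. By Lemma \ref{lem-unique}, they coincide. So the range of $E_h^{12}E_k^{23}$ lies under $E_{hk}^{13}$. For $k\neq k'$, it follows that
\[E_{k'}^{23}E_h^{12}E_k^{23}=(E_h^{12}E_{k'}^{23})^*(E_h^{12}E_k^{23})=0.\]
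Hence $E_h^{12}$ commutes with $E_k^{23}$, and $E_h^{12}E_k^{23}\leq E_{hk}^{13}$.

Let $\cB\subset\cA$ be generated by the slices $(\psi\otimes\mathrm{id})(E_g)$ with $\psi\in\cA_*$. By flip symmetry, it is also generated by the slices $(\mathrm{id}\otimes\psi)(E_g)$. The commutation just proved says that slices of the first kind commute with those of the second. Thus $\cB$ is abelian. It is invariant under $\Gamma\times\Lambda$, and $E_g\in\cB\ot\cB$ by the slice map theorem.

Write $\cB=L^\infty(\Omega)$ for a non-singular action of $\Gamma\times\Lambda$ on a standard probability space. The $E_g$ are the level sets of a Borel map $F\colon\Omega^2\to\Aut(C)$, and almost everywhere
\[F(x,y)F(y,z)=F(x,z),\qquad F(\gamma\lambda x,\delta\lambda y)=\gamma F(x,y)\delta^{-1}.\]
By Fubini's theorem, $F(x,y)=\theta(x)\theta(y)^{-1}$ for a Borel map $\theta\colon\Omega\to\Aut(C)$. Then $\theta(\gamma x)=\gamma\theta(x)$ a.e. Also $\theta(\lambda x)^{-1}\theta(x)$ is a.e.\ equal to a constant $\rho(\lambda)$, and $\rho$ is a homomorphism. The level sets of $\theta$ are projections $e_g\in\cA$ with sum $1$ and $(\gamma,\lambda)(e_g)=e_{\gamma g\rho(\lambda)^{-1}}$.

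The $\Gamma$-translates of $e_g$ are orthogonal, so $\Tr(e_g)\leq\Tr(p)$. Choose $g$ with $\Tr(e_gr)>0$. Since $\ker\rho$ fixes $e_g$, we have $|\ker\rho|\Tr(e_gr)\leq\Tr(e_g)$, and $\ker\rho$ is finite. Finally, $c\mapsto\Tr_\Lambda(\sum_{g\in c}e_g)$ is a non-zero finite $\Gamma$-invariant measure on $\Aut(C)/\rho(\Lambda)$. So $\Gamma$ has a finite orbit there, and $\rho(\Lambda)$ has finite index. This proves (iii).
\end{proof}

\section{Rigidity for the group factors}\label{sec-factor}

\begin{proof}[Proof of Theorem \ref{thm-wstar}]
(i) The embedding $\theta$ defines an $L(\Gamma_1)$-$L(\Gamma_2)$-bimodule $\cH$ of right dimension $t$. Let $R$ be the hyperfinite ${\rm II}_1$ factor. Let $(\gamma_1,\gamma_2)$ act on $\cA=\bB(\cH)\ot R$ by conjugation with the operator $\eta\mapsto\theta(u_{\gamma_1})\eta u_{\gamma_2}^*$ on $\cH$. Suppose that $\cH$ has dimension $s\in(0,\infty]$ over $L(\Gamma_i)$. Modules over the factor $L(\Gamma_i)\ot R^{\rm op}$ are classified by dimension, so $\cH\otimes L^2(R)\simeq\ell^2(\Gamma_i)\otimes\mathcal K$ for a right $R$-module $\mathcal K$ of dimension $s$. The projection onto $\delta_e\otimes\mathcal K$ belongs to $\cA$ and is a fundamental domain of trace $s$. Thus $\cA$ is a coupling from $\Gamma_1$ to $\Gamma_2$ (compare \cite{ipr}).

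By Theorem \ref{thm-taut}, the left dimension of $\cH$ is finite, so the image of $\theta$ has finite index. By uniqueness, the projections $E_\varphi$ commute with all unitaries of $R$, and so lie in $\bB(\cH)$. Their ranges $\cH_\varphi$ satisfy $t=\sum_{\varphi\in\Gamma_2\backslash I}\dim\cH_\varphi$ by \eqref{eq-covol}. Hence $t$ is an integer.

If $t=1$, then $\cH=L^2(L(\Gamma_2))$, and the non-zero $\cH_\varphi$ are lines indexed by a single $\Gamma_2$-orbit. Let $w$ be a unit vector in one of them, $\cH_\varphi$. The vectors $wu_\delta$, $\delta\in\Gamma_2$, are orthonormal, so $w^*w=1$ and $w$ is a unitary. For $\gamma\in\Gamma_1$, we have $\theta(u_\gamma)w\in\cH_{\varphi\gamma^{-1}}$. So $\delta=\varphi\gamma\varphi^{-1}$ belongs to $\Gamma_2$, and this line is $\mathbb Cwu_\delta$. This gives the formula for $\theta$.

(ii) The group $\Lambda$ has infinite conjugacy classes, and the construction above makes it von Neumann equivalent to $\Gamma$. It has no non-trivial finite normal subgroup, so Theorem \ref{thm-main} identifies it with a finite index subgroup of $\Aut(C)$. By (i), both $t$ and $1/t$ are integers, so $t=1$. The formula in (i) and surjectivity give $\varphi\Lambda\varphi^{-1}=\Gamma$.
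\end{proof}

Following \cite[Definition 1.4]{ipr}, ${\rm II}_1$ factors $A$ and $B$ are \emph{von Neumann equivalent} if some semifinite von Neumann algebra $\cA$ contains commuting copies of $A$ and $B^{\rm op}$, with intermediate standard representations $A\subset\bB(L^2(A))\subset\cA$ and $B^{\rm op}\subset\bB(L^2(B))\subset\cA$ whose rank one projections are finite in $\cA$. It is shown there that this is an equivalence relation which is implied by virtual isomorphism.

\begin{proof}[Proof of Theorem \ref{thm-factor}]
In $\bB(\ell^2\Lambda)\ot L_{\bar\omega}(\Lambda)$, the tensor product of the left regular $\omega$- and $\bar\omega$-representations is an ordinary representation of $\Lambda$. It commutes with $L_\omega(\Lambda)^{\rm op}\otimes1$, and together with $\ell^\infty(\Lambda)\otimes1$ it generates a copy of $\bB(\ell^2\Lambda)$. Hence $L_\omega(\Lambda)$ is von Neumann equivalent to $L(\Lambda)$. This proves sufficiency.

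Conversely, let $\cA$ be as in the definition, with $A=L(\Gamma)$. After cutting by a central projection, we may assume that $\cA$ has a faithful normal semifinite trace which is finite on both kinds of rank one projections. Then $\cA=\bB(L^2(B))\ot N$ for a von Neumann algebra $N$ with a faithful normal finite trace. The unitaries $u_\gamma$ lie in $B\ot N$, and conjugation by them has a fundamental domain $p\in\cA$ of finite trace.

Consider the semifinite factor $\cR=B\ot\bB(L^2(N))$. We have $\cH=L^2(\cR)=L^2(B)\otimes\HS$, where $\HS$ is the space of Hilbert-Schmidt operators on $L^2(N)$. The algebra $\cN=\bB(L^2(B))\ot N\ot N^{\rm op}$ acts on $\cH$, with the last two factors multiplying $\HS$ on the left and right. It contains the unitaries $\eta\mapsto u_\gamma\eta u_\delta^*$. Conjugation by them makes $\cN$ a coupling from $\Gamma$ to $\Gamma$, with fundamental domains $p$ and $JpJ$, where $J\eta=\eta^*$. Theorem \ref{thm-taut} gives projections $E_g\in\cN$ of finite trace whose ranges satisfy
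\[\cH=\bigoplus_{g\in\Aut(C)}\cH_g,\qquad u_\gamma\cH_gu_\delta^*=\cH_{\gamma g\delta^{-1}}.\]
Each $\cH_g$ is a bimodule over $1\otimes N'$, where $N'$ is the commutant of $N$ on $L^2(N)$. We show that this decomposition is a grading of $\cR$.

\emph{Step 1: a description of $\cH_g$.} Let $S\subset\cH$ be bounded. Call $S$ \emph{tight} if for each $\varepsilon>0$ it lies within $\varepsilon$ of $F\otimes\HS$ for some finite-dimensional subspace $F\subset B$. Call $S$ \emph{uniform} if $\sup_{\eta\in S}\|T\eta\|\to0$ as $\Tr(T^*T)\to0$, where $T$ runs over contractions in $\cN$. A single vector is uniform, and hence so is its orbit under the unitaries of $\cN$.

The projections onto the spaces $F\otimes\HS$ have finite trace in $\cN$ and increase to $1$. So do the projections $E_K=\sum_{g\in K}E_g$ for finite sets $K$. For projections $e$, $f$ taken from these two families, we have $\|(1-f)\eta\|\leq\|(1-f)e\eta\|+\|(1-e)\eta\|$. It follows that a uniform set is tight if and only if $E_K\to1$ uniformly on it.

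Let $\Gamma_0$ be any finite index subgroup of $\Gamma\cap g^{-1}\Gamma g$. It acts on $\Aut(C)$ by $k\mapsto(g\gamma g^{-1})k\gamma^{-1}$. This action fixes $g$, and its other orbits are infinite by Lemma \ref{lem-icc}. Therefore
\begin{equation}\label{eq-tight}
\eta\in\cH_g\iff\{u_{g\gamma g^{-1}}\eta u_\gamma^*:\gamma\in\Gamma_0\}\text{ is tight}.
\end{equation}

\emph{Step 2: the grading.} Bounded subsets of $F\otimes\HS$ are bounded in operator norm. Hence, if $S$, $S'$ are tight and $S'$ is bounded in operator norm, then $SS'$ is tight: approximate first $S$ and then $S'$. Adjoints also preserve tightness. By \eqref{eq-tight}, the spaces $\cR_g^0=\cH_g\cap\cR$ satisfy
\[\cR_g^0\cR_h^0\subset\cR_{gh}^0,\qquad(\cR_g^0)^*=\cR_{g^{-1}}^0.\]
For $\eta=v|\eta|\in\cH$, put $T_n(\eta)=v\min(|\eta|,n)$. This is the nearest point projection onto the convex set of elements with operator norm at most $n$, so it is $1$-Lipschitz. On a bounded subset of $F\otimes\HS$, it is a uniform limit of maps $\eta\mapsto\eta f(\eta^*\eta)$ with $f$ a polynomial. Hence $T_n$ preserves tightness. It also commutes with left and right multiplication by unitaries. By \eqref{eq-tight}, $T_n(\cH_g)\subset\cR_g^0$, so $\cR_g^0$ is dense in $\cH_g$.

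Let $\cR_e$ be the weak closure of $\cR_e^0$. Each $\cH_g$ is an $\cR_e$-bimodule. Since $xx^*\in\cR_e$ for all $x\in\cR_g^0$, the unit of $\cR_e$ is $1$. Consequently $1\otimes N'\subset\cR_e$.

\emph{Step 3: a minimal projection.} Taking a spectral projection, we find a non-zero projection $q\in\cR_e^0$. Let $S\subset\cH_e$ be the unit ball of $q\cR_eq$. For a finite rank projection $f\in\bB(L^2(N))$ and $x\in S$, we have
\[\|x-(1\otimes f)x(1\otimes f)\|_2\leq2\|(1-1\otimes f)q\|_2.\]
So $S$ is uniformly approximated by bounded subsets of spaces $L^2(B)\otimes V$, with $V\subset\HS$ finite-dimensional. Such subsets are uniform. Indeed, slicing $T^*T$ by a unit vector of $L^2(B)$ gives a positive contraction in the finite algebra $N\ot N^{\rm op}$ whose trace is at most $\Tr(T^*T)$. Hence $S$ is uniform, and so it is tight by Step 1. The two approximations together show that $S$ is totally bounded in $\cH$. Thus $q\cR_eq$ is not diffuse, and we may assume that $q$ is a minimal projection of $\cR_e$.

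Now $x^*y\in\mathbb Cq$ for $x,y\in q\cR_g^0q$. So each $q\cH_gq$ is either zero or spanned by a unitary $v_g$ of the finite factor $q\cR q$. The indices $g$ of the second kind form a subgroup $\Lambda$. We have $v_gv_h=\omega(g,h)v_{gh}$ for a $2$-cocycle $\omega$, and the $v_g$ form an orthogonal basis of $L^2(q\cR q)$. Therefore $q\cR q$, which is an amplification of $B$, is isomorphic to $L_\omega(\Lambda)$.

It remains to see that $\Lambda$ has finite index. The central support $z$ of $q$ in $\cR_e$ is a minimal central projection. It commutes with $1\otimes N'$, so it lies in $B\ot N$. The $u_\gamma$ normalize $\cR_e$ and preserve the finite trace of $B\ot N$. Hence a finite index subgroup of $\Gamma$ fixes $z$. For $\gamma$ in this subgroup, there is $v\in\cR_e$ with $vv^*=q$ and $v^*v=u_\gamma qu_\gamma^*$. Then $vu_\gamma$ is a non-zero element of $q\cH_\gamma q$, and so $\gamma\in\Lambda$.
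\end{proof}

\end{document}
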